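# Fourier's law and the nonlinear heat equation for deterministic map lattices coupled by collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattices of chaotic maps, for instance iterates of a Sinai billiard map, whose sites carry a conserved energy and interact through collisions of Keller–Liverani type. The dynamics is deterministic and measure preserving, it can be time reversible, and the energies act back on the chaotic variables. All microscopic parameters are fixed as the system grows. We prove that the Green–Kubo diffusivity exists and is finite and positive, that the energy profile converges in probability to the solution of the nonlinear heat equation, and that the steady state between two reservoirs obeys Fourier's law.

## 1. Introduction

Keller and Liverani [KL] proved uniqueness of the SRB measure and exponential mixing for lattices of expanding maps coupled by collisions; see [BS] for later work. Their model is a caricature of the lattices of colliding billiards of [BLPS], for which Gaspard and Gilbert [GG] had argued that Fourier's law holds. The underlying question is whether heat conduction can be derived from an interacting deterministic dynamics.

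**Previous results.** Diffusion is known for independent particles [BuS], and fluid equations are known for hard spheres in a dilute limit [DHM]. For interacting chaotic lattices, the strongest results I know are the following.

- Dolgopyat and Liverani [DL] derived a stochastic equation for the energies of finitely many coupled geodesic flows, as the coupling tends to zero.
- Bricmont and Kupiainen [BK] treated energy conserving coupled maps at fixed small coupling. Their chaotic variables do not feel the energy, the total energy in the infinite lattice is small, and the limit equation is linear.
- Canestrari, Liverani and Olla [CLO] derived the linear heat equation for the *expected* energy of a harmonic chain of $N$ sites driven by an external expanding map. The time scale of the forcing must be at most $N^{-\alpha}$ with $\alpha>6$. They identify a fixed time scale as the final objective, and note that for completely deterministic models even the existence of the thermal diffusivity is unproved.

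**What is new.** Theorems A–C below give the Green–Kubo formula, the nonlinear heat equation as a law of large numbers, and the stationary Fourier law. They hold at positive energy density, with feedback, and with no microscopic parameter depending on $N$. They cover time reversible lattices of dispersing billiard maps, and no Markov property of the collision sets is assumed. To my knowledge these are the first such results for an interacting deterministic system that is not built by coding a Markov process.

**Limitations.** Time is discrete, each site has finitely many energy levels, and the system is not a Hamiltonian flow. Just as [KL] require a sufficiently expanding map, we require a sufficiently mixing one, such as a fixed high iterate. We do not treat the specific models of [GG] or [CLO].

**Method.** We first show that the energies have *exactly* the law of a hidden Markov system that still has product invariant measures (§3). We then prove a Lasota–Yorke type inequality, which bounds a Dirichlet form by the entropy production although all sites are updated at once (§4). A Liouville theorem (§5) identifies the current.

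The architecture of §§5–8 is the entropy method [GPV, ELS] and Varadhan's non-gradient method [V, KLO], with a sector condition as in [X]. Since those results do not apply to our dynamics, we prove what we need. This includes a short proof of Varadhan's closed forms theorem; for other approaches see [BaS, FGW]. The construction in §3 was suggested by the fact that states near the maximally mixed state are separable [Br].

## 2. Model and results

### 2.1 The model

Fix integers $d,K\ge1$, a probability space $(M,m)$, and $m$-preserving maps $T_0,\dots,T_K$. Site $i$ carries a point $x_i\in M$ and an energy $\eta_i\in\{0,\dots,K\}$. The lattice is $\mathbb Z^d$, a torus $(\mathbb Z/N)^d$ with $N\geq 3$, or a box.

Fix a finite partition of $M$ into cells $A_a$, $a\in\mathcal A$, with $p_a=m(A_a)>0$. The *label* $a_i$ of site $i$ is the index of the cell containing $x_i$. Each label has a direction in $\{0,\pm e_1,\dots,\pm e_d\}$. Labels of direction $0$ are called *idle*, and we assume there is at least one. For some ordered pairs $(a,a')$ we are given an invertible $m$-preserving map $\iota_{a'a}:A_a\to A_{a'}$, and $\iota_{aa}$ is the identity.

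Let $e\in\{e_1,\dots,e_d\}$. The bond $b=\{i,i+e\}$ is *active* if $a_i$ has direction $e$ and $a_{i+e}$ has direction $-e$. A *collision rule* specifies, for each $e$, a permutation
$$(a,k,\bar a,\bar k)\mapsto(a',k',\bar a',\bar k'),\qquad k+\bar k=k'+\bar k',$$
of the active label–energy quadruples. For each quadruple it also specifies one of two actions on the points, using the given maps:
$$(x,\bar x)\mapsto(\iota_{a'a}x,\ \iota_{\bar a'\bar a}\bar x)\qquad\text{or}\qquad(x,\bar x)\mapsto(\iota_{a'\bar a}\bar x,\ \iota_{\bar a'a}x).$$
The second is a measure preserving version of the exchange in [KL].

Let $\Phi_b$ apply the rule if $b$ is active, and do nothing otherwise. Active bonds are disjoint and directions are unchanged, so the $\Phi_b$ commute. The dynamics is
$$\mathbf F=\mathbf F_0\circ\Phi,\qquad \Phi=\prod_b\Phi_b,\qquad \mathbf F_0(x,\eta)_i=(T_{\eta_i}x_i,\eta_i).$$
The current from $i$ to $i+e$ is $j_{i,e}=\eta_{i+e}\circ\Phi_{\{i,i+e\}}-\eta_{i+e}$.

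For $0<\rho<K$, let $\nu_\rho$ be the product measure under which $x_i\sim m$ and, independently, $\mathbb P(\eta_i=k)\propto \exp(\lambda k)$. Here $\lambda=\lambda(\rho)$ is chosen so that $\eta_i$ has mean $\rho$. These measures are $\mathbf F$-invariant. We write $\chi(\rho)$ for the variance of $\eta_i$, and $\nu_0,\nu_K$ for the degenerate limits.

Let $\mathcal L_k$ be the transfer operator of $T_k$. Put $J_{a'a}f=1_{A_{a'}}\,f\circ\iota_{a'a}^{-1}$, with $J_{a'a}=0$ if $\iota_{a'a}$ is not given. We make three assumptions.

**(H1) Irreducibility.** For each $e$, any pair of energies can be turned into any other pair with the same sum by successive collisions with suitably chosen labels.

**(H2) Isotropy (only if $d\ge2$).** The group of linear symmetries of $\mathbb Z^d$ acts on $M$ preserving $m$. Its combined action on sites and points commutes with $\mathbf F_0$ and permutes the $\Phi_b$ as it permutes the bonds.

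**(H3) Mixing.** There is a seminormed space of bounded measurable functions, containing $1$ and invariant under all $\mathcal L_k$ and $J_{a'a}$, such that
$$\|1\|\le C_0,\quad |m(f)|\le C_0\|f\|,\quad \|J_{a'a}f\|\le C_0\|f\|,\quad \|\mathcal L_kf-m(f)\|\le\theta\|f\|.$$
We require $\theta\le\theta_0$, where $\theta_0>0$ is determined in §3 and depends only on $C_0$, $K$ and $(p_a)$.

### 2.2 Results

**Theorem A (Green–Kubo).** *For every $\rho\in(0,K)$ the limit*
$$D(\rho)=\lim_{t\to\infty}\frac1{2t\chi(\rho)}\sum_{0\le n,n'<t}\ \sum_{i\in\mathbb Z^d}\nu_\rho\big(j_{0,e_1}\circ\mathbf F^n\cdot j_{i,e_1}\circ\mathbf F^{n'}\big)$$
*exists. Moreover $0<c\le D(\rho)\le C$, with $c,C$ independent of $\rho$ and $\theta$.*

As a pointwise limit of continuous functions, $D$ is Borel. Put
$$\Theta(\rho)=\int_0^\rho D,\qquad \pi^N_t=N^{-d}\sum_i\eta_i(t)\,\delta_{i/N}.$$
In the next two theorems the initial points $x_i$ are independent with law $m$, and independent of the initial energies. The initial energies may be deterministic.

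**Theorem B (heat equation).** *On the torus, suppose that $\pi^N_0\to v_0(r)\,dr$ weakly, in probability. Then for every $s>0$ we have $\pi^N_{\lfloor sN^2\rfloor}\to v_s(r)\,dr$ weakly, in probability. Here $v$ is the $[0,K]$-valued weak solution, with initial value $v_0$, of*
$$\partial_sv=\Delta\Theta(v)=\operatorname{div}\big(D(v)\nabla v\big)\qquad\text{on }\mathbb T^d.$$
*Moreover, for smooth $G$ and $S>0$,*
$$N^{-d-1}\sum_{t<SN^2}\sum_iG\big(\tfrac t{N^2},\tfrac iN\big)\,\mathbb E\,j_{i,e}(t)\longrightarrow\int_0^S\!\!\int\partial_eG\;\Theta(v)\,dr\,ds .$$

Existence and uniqueness of $v$ are standard, since $\Theta$ is increasing and bi-Lipschitz.

For the open system take $d=1$, the sites $0,\dots,N$, and $\rho_\pm\in(0,K)$. After each step, replace the states of sites $0$ and $N$ by the next terms of two independent i.i.d. sequences, with one-site laws $\nu_{\rho_-}$ and $\nu_{\rho_+}$. These sequences are the reservoirs, and can be regarded as part of the initial condition.

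**Theorem C (Fourier's law).** *For each $N$, the law of the labels and energies converges as $t\to\infty$ to a limit independent of the initial energies. The mean current $\mathcal J_N$ through a bond in this steady state satisfies*
$$\lim_{N\to\infty}N\mathcal J_N=-\int_{\rho_-}^{\rho_+}D(\rho)\,d\rho .$$
*In the steady state, $\pi^N\to v(r)\,dr$ in probability, where $\Theta(v(r))=(1-r)\Theta(\rho_-)+r\Theta(\rho_+)$.*

In terms of the temperature $\mathsf T=-1/\lambda$, the conductivity is $D\chi/\mathsf T^2$.

### 2.3 Examples

Suppose the transfer operator of a map $T$ has a spectral gap on a space on which $m$ and the $J_{a'a}$ are bounded. Then (H3) holds for $T_k=T^{n_k}$ as soon as all $n_k\ge n_0$. With the space $BV$, this covers mixing, Lebesgue preserving, piecewise $C^2$ expanding interval maps, with arbitrary intervals as cells and translations as the maps $\iota$.

It also covers the collision map $T$ of a finite horizon Sinai billiard on $\mathbb T^2$, with its smooth invariant measure $m$. Demers and Zhang constructed a norm for which $m$ is continuous and $\|\mathcal L^nf-m(f)\|\le C\vartheta^n\|f\|$ with $\vartheta<1$. In this norm, indicators of rectangles in the collision coordinates are bounded multipliers. See [DZ1], [DZ2, Lemma 5.3] and [DPZ, §3].

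**A reversible billiard lattice.** Let $d\in\{1,2\}$ and $K=2$. Take the table with discs of radii $0.4$ and $0.2$, centred at $(0,0)$ and $(\frac12,\frac12)$. Put $T_k=T^{n(k+1)}$, so that a site with more energy runs faster.

To each direction $\pm e$ assign two cells of the same mass $p$. The cell of type 1 consists of the collisions on a short arc of the large disc, centred in that direction. The cell of type 2 consists of the collisions on the two adjacent arcs of half that length. The rest of $M$ is idle. An active bond acts as follows, and changes nothing else.

| Types | Action |
|---|---|
| $(1,1)$ | exchange the energies; exchange the points and apply the reflection $e\mapsto-e$ to them |
| $(1,2)$ | energies $(2,0)\leftrightarrow(1,1)$ |
| $(2,1)$ | energies $(0,2)\leftrightarrow(1,1)$ |
| $(2,2)$ | energies $(2,1)\leftrightarrow(1,2)$ |

(H1) and (H2) are clear. The symmetries of the table commute with $T$ and permute the cells. Taking the maximum of the norm over them makes them isometries, so (H3) holds for $n\ge n_0$.

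Let $I$ be the billiard time reversal at every site. Since $\Phi$ is an involution commuting with $I$, the involution $\mathcal R=\Phi\circ I$ satisfies $\mathcal R\mathbf F\mathcal R=\mathbf F^{-1}$. We show in §8 that
$$\lim_{n\to\infty}D(\rho)=p^2\frac{d}{d\rho}\big[\rho+\nu_\rho(\eta_0=2)\big].\tag{2.1}$$
The right side is not constant. Hence the heat equation is nonlinear for every sufficiently large fixed $n$.

## 3. An exact hidden Markov representation

**Proposition 3.1.** *If $\theta\le\theta_0$, there are a countable product $(Z,\zeta)$ of fair coins and Markov kernels $Q_{(0)},\dots,Q_{(K)}$ on $Y=Z\times\mathcal A$ such that, with $\gamma=\zeta\otimes p$,*
$$\gamma Q_{(k)}=\gamma,\qquad Q_{(k)}(y,\cdot)\ge\tfrac14\gamma,\tag{3.1}$$
*and the following holds.*

*Give site $i$ the state $\xi_i=(y_i,\eta_i)$, where $y_i=(z_i,a_i)$. In each step, first apply the collision rule, exchanging the $z$'s whenever the points would be exchanged. Then move the $y_i$ independently with the kernels $Q_{(\eta_i)}$. Start from independent $y_i\sim\gamma$. Then the process of labels and energies has the same law as in the deterministic system. This also holds with reservoirs.*

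*Proof.* **Step 1: reduction to one point.** Fix a finite history of labels and energies that is compatible with the collision rule. It determines the path of each initial point through the lattice, and the maps applied to that point. The history occurs exactly when each point has the prescribed labels. Its probability is therefore a product over points. The same is true in the Markov system, following the variables $z$.

Consider one point. It starts in cell $a_0$, is moved to cell $a_0'$ by the collision (possibly $a_0'=a_0$), is mapped by $T_{k_0}$ into cell $a_1$, and so on up to $a_t$. Note that $p_{a_n'}=p_{a_n}$. Encode this itinerary by the letters $\alpha_n=(a'_{n-1},k_{n-1},a_n)$, in the finite alphabet $\mathcal A\times\{0,\dots,K\}\times\mathcal A$. It suffices to match the probabilities of all itineraries.

**Step 2: the deterministic probabilities.** Write $1_a=1_{A_a}$, and let $\mathsf E$ be conditional expectation on the partition. For any nonempty word $\omega=\alpha_1\cdots\alpha_r$ put
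$$\beta(\omega)=\frac{m\big(1_{a_r}\,\mathcal L_{k_{r-1}}J_{a'_{r-1}a_{r-1}}(1-\mathsf E)\cdots\mathcal L_{k_1}J_{a_1'a_1}(1-\mathsf E)\,\mathcal L_{k_0}1_{a_0'}\big)}{p_{a_0'}p_{a_1}\cdots p_{a_r}}.$$
The probability of an itinerary is the same numerator without the factors $1-\mathsf E$. Insert $1=\mathsf E+(1-\mathsf E)$ in their places, and use $J_{a'a}\mathsf Ef=1_{a'}\,m(1_af)/p_a$. The probability becomes
$$p_{a_0}\cdots p_{a_t}\sum_{\omega_1\cdots\omega_l=\alpha_1\cdots\alpha_t}\beta(\omega_1)\cdots\beta(\omega_l),\tag{3.2}$$
where the sum is over all ways of cutting the word into nonempty blocks.

The operator $1-\mathsf E$ kills constants, and the range of $J_{a'a}(1-\mathsf E)$ has mean zero. So for $r\ge2$ each $\mathcal L_k$ in $\beta$ may be replaced by $\mathcal L_k-m(\cdot)$. Thus (H3) gives
$$|\beta(\alpha)-1|\le C_1\theta,\qquad|\beta(\omega)|\le(C_1\theta)^{|\omega|}\quad(|\omega|\ge2),\tag{3.3}$$
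with $C_1$ depending only on $C_0$ and $(p_a)$. Since $\mathcal L_k1=1$ and $m\circ\mathcal L_k=m$, summing over the first or the last label gives
$$\sum_{a_0'}p_{a_0'}\beta(\omega)=\sum_{a_r}p_{a_r}\beta(\omega)=\begin{cases}1,&r=1,\\0,&r\ge2.\end{cases}\tag{3.4}$$

**Step 3: the kernels.** Let $z=(z_\omega)$ be independent fair signs indexed by nonempty words. For a letter $\alpha=(a',k,a)$, let $S_\alpha(z,d\tilde z)$ be the kernel that sets $\tilde z_{\omega\alpha}=z_\omega$ for all $\omega$ and draws the other coordinates afresh. It preserves $\zeta$. Put
$$v_\alpha(z)=\frac1{16}\Big(z_\alpha-\sum_{a''}p_{a''}z_{(a'',k,a)}\Big),\qquad \ell_\alpha(z)=8\sum_\omega2^{|\omega|}\beta(\omega\alpha)z_\omega .$$
Then $|v_\alpha|\le\frac18$. By (3.3) we can choose $\theta_0$ so that $|\beta(\alpha)-1|+|\ell_\alpha|\le\frac18$. Define $Q_{(k)}\big((z,a'),(d\tilde z,a)\big)=p_aH_\alpha(z,d\tilde z)$, where
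$$H_\alpha(z,d\tilde z)=\tfrac12S_\alpha(z,d\tilde z)+\big(\beta(\alpha)-\tfrac12+v_\alpha(\tilde z)+\ell_\alpha(z)\big)\zeta(d\tilde z).$$
The bracket is at least $\frac14$. The sum over $a_r$ in (3.4) shows that $Q_{(k)}$ has total mass one. The sum over $a_0'$, together with $\sum_{a'}p_{a'}v_\alpha=0$, shows that $Q_{(k)}$ preserves $\gamma$. This proves (3.1).

**Step 4: comparison.** On densities with respect to $\zeta$, the kernel $H_\alpha$ acts by
$$H_\alpha^*1=\beta(\alpha)+v_\alpha,\qquad H_\alpha^*z_\omega=\tfrac12z_{\omega\alpha}+8\cdot2^{|\omega|}\beta(\omega\alpha).$$
The itinerary has probability $p_{a_0}\cdots p_{a_t}\,\zeta(H^*_{\alpha_t}\cdots H^*_{\alpha_1}1)$. Expand this expression, and cut the word each time the constant term is chosen. A block of length one contributes $\beta(\alpha)$. A block $\omega$ of length $r\ge2$ contributes
$$\tfrac1{16}\cdot2^{-(r-2)}\cdot8\cdot2^{r-1}\Big(\beta(\omega)-\sum_{a_0'}p_{a_0'}\beta(\omega)\Big)=\beta(\omega),$$
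by (3.4). We recover (3.2). ∎

The currents are functions of labels and energies. We may therefore work with the Markov system from now on. We keep the notation $\Phi$ and $\nu_\rho$, with $\gamma$ in place of $m$.

## 4. Functional inequalities

In this section the lattice is a torus or a box, and norms are those of $L^2(\nu)$ with $\nu=\nu_\rho$. Constants do not depend on the size of the lattice, on $\rho$, or on $\theta$.

For a set of sites $B$ we use the following operators.

- $Q_B$ applies the kernels at the sites of $B$, and $Q$ applies them at all sites.
- $\Gamma_B$ averages over the variables $y_i$, $i\in B$.
- $\Pi_B$ is conditional expectation given the states outside $B$ and the total energy in $B$. It does not depend on $\rho$. We put $\nabla_B=1-\Pi_B$.

Observables evolve by $Uu=(Qu)\circ\Phi$. Densities evolve by $P=U^*$, that is, $Pf=Q^*(f\circ\Phi^{-1})$. We write $\mathcal E(u)=\sum_b\|\nabla_bu\|^2$, and $\sigma_{ii'}$ for the exchange of $\xi_i$ and $\xi_{i'}$.

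**Lemma 4.1.** *For $|B|\ge2$,* $\displaystyle\ \|\nabla_Bu\|^2\le\frac C{|B|}\sum_{\{i,i'\}\subset B}\|\nabla_{\{i,i'\}}u\|^2$.

*Proof.* Let $g_n$ be the spectral gap of $n^{-1}\sum_{\{i,i'\}}\nabla_{\{i,i'\}}$ on $n$ sites, minimized over the total energy. Caputo [C, Theorem 3.1] proved, for any product measure conditioned on a sum, that
$$g_n\ge(3g_3-1)(1-2/n)+1/n.$$
So we need $g_3>\frac13$.

Fix one of the finitely many values $E$ of the total energy of three sites. We must show that $\sum_{i=1}^3\mathbb E[\,\cdot\,|\xi_i]$ has norm less than $2$ on mean zero functions. Its nonzero spectrum there consists of numbers $1+2\mu$ and $1-\mu$, where $\mu$ is an eigenvalue of $\mathcal K\phi(\xi_1)=\mathbb E[\phi(\xi_2)|\xi_1]$ on mean zero functions. It suffices to prove $-\frac12\le\mu<\frac12$.

If $\mu\ne0$, the eigenfunction $\phi$ depends only on the energy. Then $\mathcal K\phi(k)$ is the average of $\phi$ over the integer interval $I_k=[\max(0,E-k-K),\min(K,E-k)]$. The increments $\phi'_k=\phi(k+1)-\phi(k)$ satisfy $\mu\phi_k'=-\sum_lc_{kl}\phi'_l$, where
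$$c_{kl}=\mathbb P(\eta_2>l\mid\eta_1=k)-\mathbb P(\eta_2>l\mid\eta_1=k+1)\ge0,\qquad\sum_lc_{kl}=\tfrac12 .$$
Hence $|\mu|\le\frac12$.

We have $c_{kl}>0$ exactly when $E-1-K\le k+l\le E-1$, which is a symmetric relation. Some $I_k$ is the whole range of $\eta_2$, so some index $k_*$ is related to every index, including itself. Suppose $\mu=\frac12$. If $|\phi'_k|$ is maximal, then $\phi'_l=-\phi'_k$ for all $l$ related to $k$. So $|\phi'_{k_*}|$ is maximal and $\phi'_{k_*}=-\phi'_{k_*}$. Then $\phi$ is constant, a contradiction. ∎

For distinct sites $i,i',i''$, conjugating by $\sigma_{i'i''}$ gives
$$\|\nabla_{\{i,i'\}}u\|\le\|\nabla_{\{i,i''\}}u\|+\|u\circ\sigma_{i'i''}-u\|.\tag{4.1}$$
Also $\|u\circ\sigma_b-u\|\le2\|\nabla_bu\|$ for a bond $b$. Hence, for every finite $B$ and a fixed cube $\hat B\supset B$ of side at least two,
$$\|\nabla_Bu\|\le C_B\sum_{b\subset\hat B}\|\nabla_bu\|.\tag{4.2}$$

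For a bounded probability density $f$, put
$$H(f)=\nu(f\log f),\qquad\delta(f)=H(f)-H(Pf),$$
$$\mathcal D_B(f)=\|\nabla_B\sqrt f\|^2,\qquad\mathcal I_B(f)=\|(1-\Gamma_B)\sqrt f\|^2 .$$
Let $\mathcal D=\sum_b\mathcal D_b$ and $\mathcal I=\sum_b\mathcal I_b$.

**Proposition 4.2.** $\ \mathcal I(Pf)\le C\delta(f)$ *and* $\ \mathcal D(Pf)\le C\big(\delta(f)+\mathcal I(f)\big)$.

*Proof.* **Step 1: monotonicity.** Both $\mathcal D_B$ and $\mathcal I_B$ are integrals of $(\sqrt{f(\xi)}-\sqrt{f(\xi')})^2$ over pairs that agree outside $B$. The function $(\sqrt s-\sqrt t)^2$ is convex and homogeneous. So neither functional increases under a Markov kernel that neither reads nor changes the states in $B$.

They do not increase under $Q_i^*$ with $i\in B$ either. Indeed $\mathcal D_B(f)=1-\|\Pi_B\sqrt f\|^2$, while $\sqrt{Q_i^*f}\ge Q_i^*\sqrt f$ and $\Pi_BQ_i^*=\Pi_B$. The same argument works with $\Gamma_B$.

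**Step 2: local entropy production.** Put $\delta_W(g)=H(g)-H(Q_W^*g)$. This is the relative entropy of $g(\xi)\,\nu(d\xi)Q_W(\xi,d\xi')$ with respect to $Q_W^*g(\xi')\,\nu(d\xi)Q_W(\xi,d\xi')$. Relative entropy dominates the squared $L^2$ distance between the square roots of the densities. So (3.1) gives
$$\delta_W(g)\ge4^{-|W|}\iint\Big(\sqrt{g(\xi)}-\sqrt{Q_W^*g(\xi')}\Big)^2\nu(d\xi)\,\Gamma_W(\xi,d\xi')\ge4^{-|W|}\,\mathcal I_W(g).$$
By the data processing inequality, $\delta_W(Q_i^*g)\le\delta_W(g)$ for $i\notin W$.

For a bond $b$, let $W(b)$ be the union of the bonds meeting $b$. Put $g_b=Q^*_{W(b)^c}(f\circ\Phi^{-1})$. Take a family of bonds with disjoint sets $W(b)$, and apply the kernels to these sets one after another. Telescoping the entropy and using data processing gives $\sum\delta_{W(b)}(g_b)\le\delta(f)$ over the family. All bonds can be split into boundedly many such families. Therefore
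$$\sum_b\mathcal I_{W(b)}(g_b)\le C\delta(f).\tag{4.3}$$

**Step 3: a local inequality.** Fix $b$, write $W=W(b)$, and let $\Phi'$ be the product of the $\Phi_{b'}$ with $b'$ meeting $b$. We claim that
$$\|\nabla_bu\|\le C\big(\|(1-\Gamma_W)u\|+\|(1-\Gamma_b)(u\circ\Phi')\|\big).\tag{4.4}$$
By the triangle inequality we may assume $u=\Gamma_Wu$. On the event that all labels in $W\setminus b$ are idle, $\Phi'=\Phi_b$. The function $u\circ\Phi_b$ does not depend on these labels. So the last norm in (4.4) is at least $c\|(1-\Gamma_b)(u\circ\Phi_b)\|$.

Now fix the states outside $b$ and the total energy in $b$. Then $u$ is a function on a finite set of energy pairs. If $u\circ\Phi_b$ does not depend on the labels in $b$, it equals $u$, as one sees by taking idle labels. Then $u$ is constant, by (H1). Equivalence of norms in finite dimension gives (4.4).

**Step 4.** We have $Pf=Q_W^*g_b$. Also, $g_b\circ\Phi'$ is obtained from $f$ by collisions and kernels that do not involve the sites of $b$. By Step 1 and (4.4),
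$$\mathcal I_b(Pf)\le\mathcal I_W(g_b),\qquad\mathcal D_b(Pf)\le\mathcal D_b(g_b)\le C\big(\mathcal I_W(g_b)+\mathcal I_b(f)\big).$$
Sum over $b$ and use (4.3). ∎

Combining the two inequalities gives
$$\mathcal D(P^2f)\le C\big(H(f)-H(P^2f)\big).\tag{4.5}$$
Take $f=1+\varepsilon(u-\nu(u))$ with $u$ bounded, and let $\varepsilon\to0$. This gives
$$\mathcal E(P^2u)\le C\big(\|u\|^2-\|P^2u\|^2\big).\tag{4.6}$$

**Lemma 4.3 (sector condition).** $\ |\langle u,(1-U^2)v\rangle|\le C\,\mathcal E(u)^{1/2}\mathcal E(v)^{1/2}$.

*Proof.* The operator $U^2$ is a product of boundedly many contractions $R$. Each is either $Q$, or composition with the $\Phi_b$ of a set of disjoint bonds. Let $\Pi$ be the product of all $\Gamma_i$ in the first case, and of the corresponding $\Pi_b$ in the second. These projections commute, so $\|(1-\Pi)u\|^2\le C\mathcal E(u)$.

Since $R\Pi=\Pi R=\Pi$, we have $1-R=(1-\Pi)(1-R)(1-\Pi)$. So the asserted bound holds for $R$, and both $\|(1-R)u\|$ and $\|(1-R^*)u\|$ are at most $C\mathcal E(u)^{1/2}$. These three bounds pass to products, because
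$$1-RR'=(1-R)+(1-R')-(1-R)(1-R').\qquad∎$$

## 5. A Liouville theorem

We now work on $\mathbb Z^d$, with $\nu=\nu_\rho$ and $0<\rho<K$. Translations are denoted by $\tau_i$. A *local* function is a bounded measurable function of finitely many sites.

Let $\mathcal C$ be the space of local $g$ such that $\Pi_Bg=0$ for some finite $B$. It contains the current $j_e=j_{0,e}$. It also contains $Ug-g$ and $\tau_ig-g$ for every local $g$.

**Definition.** A *response* at $\rho$ is a translation invariant linear functional $\Lambda$ on $\mathcal C$ such that, for every finite $B$,
$$|\Lambda(g)|\le C_B\|g\|\qquad\text{for all local $g$ with }\Pi_Bg=0.$$
Its *slopes* are the numbers $\Lambda(\eta_e-\eta_0)$. It is *steady* if $\Lambda(Ug-g)=0$ for all local $g$.

Responses describe the corrections of order $1/N$ to local equilibrium. By the Riesz theorem, a response is the same as a family $V_B\in L^2(\nu)$ with
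$$\nabla_{B'}V_B=V_{B'}\quad(B'\subseteq B),\qquad V_{B+i}=\tau_iV_B.\tag{5.1}$$
The correspondence is $\Lambda(g)=\nu(V_Bg)$ whenever $\Pi_Bg=0$.

**Lemma 5.1 (closed forms).** *If all slopes of a response vanish, there are local functions $f_n$ such that $\sum_i\nabla_b\tau_if_n\to V_b$ in $L^2$ for every bond $b$.*

*Proof.* For a finite permutation $\sigma$ of the coordinates, put $c(\sigma)=V_B\circ\sigma-V_B$, where $B$ contains the sites that are moved. By (5.1) this does not depend on $B$. We have $c(\sigma\circ\sigma')=c(\sigma)\circ\sigma'+c(\sigma')$. In particular, $\|c(\cdot)\|$ is subadditive and invariant under inversion.

**Step 1: $\|c(\sigma_{0i})\|=o(|i|)$.** Let $\kappa_n=\sigma_{(n-1)e,ne}\circ\cdots\circ\sigma_{0,e}$. This permutation carries $\xi_0$ to the site $ne$. With $(\tau_e\xi)_i=\xi_{i+e}$ and $\Psi=\tau_e\circ\sigma_{0,e}$, the cocycle identity gives
$$c(\kappa_n)=\sum_{l<n}c(\sigma_{0,e})\circ\Psi^l.$$
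The map $\Psi$ permutes the coordinates. It fixes $\xi_0$, and all its other orbits are infinite. By the mean ergodic theorem,
$$c(\kappa_n)/n\to\phi(\xi_0):=\nu\big(c(\sigma_{0,e})\,\big|\,\xi_0\big)\quad\text{in }L^2 .$$

We claim that $\phi=0$. Let $\kappa_n'$ be $\kappa_n$ followed by its translate that carries $\xi_{-e}$ to $(n-1)e$. Then $c(\kappa_n')/n\to\phi(\xi_{-e})+\phi(\xi_0)$. For $b=\{-e,0\}$, the function
$$\nabla_bc(\kappa'_n)=V_{b+ne}\circ\kappa_n'-V_b$$
is bounded in $L^2$. So $\phi(\xi_{-e})+\phi(\xi_0)$ is a function of $\eta_{-e}+\eta_0$. This forces $\phi$ to be an affine function of the energy. But $\nu(\phi)=0$ and $\nu(\phi(\xi_0)\eta_0)=\Lambda(\eta_e-\eta_0)=0$. Hence $\phi=0$.

Since $\sigma_{0,ne}=\kappa_{n-1}^{-1}\circ\kappa_n$, Step 1 follows along the axes. The identity $\sigma_{ii''}=\sigma_{ii'}\sigma_{i'i''}\sigma_{ii'}$ gives the general case.

**Step 2: the size of $V_B$.** Let $A\subset B$ be concentric cubes of sides $n$ and $3n$. Apply (4.1) with $i''$ adjacent to $i$. By Step 1, $\|\nabla_{\{i,i'\}}V_B\|=o(n)$ uniformly over pairs in $B$. Lemma 4.1 then gives
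$$\|V_B\|^2=o(n^{d+2}).$$

**Step 3: boundary terms.** For a set $A'$, write $u_{A'}=\nu(V_B\mid\xi_l,\ l\in A')$. Fix $i\in A$ and put $A'=A\setminus\{i\}$. The functions $\Delta_l=u_{A'\cup\{l\}}-u_{A'}$, for $l\notin A'$, are projections of $V_B$ onto mutually orthogonal subspaces. So some $l\in B\setminus A$ satisfies
$$\|\Delta_l\|^2\le\|V_B\|^2/|B\setminus A|=o(n^2).$$
Moreover, $\Delta_l\circ\sigma_{il}-\Delta_i$ is the conditional expectation of $c(\sigma_{il})$ given the states in $A$. Hence $\|\Delta_i\|=o(n)$, uniformly in $i$. If a bond $b$ meets $A$ only at $i$, then
$$\|\nabla_bu_A\|=\|\nabla_b\Delta_i\|=o(n).$$

**Step 4.** Put $f_n=n^{-d}u_A$ and consider $\sum_i\nabla_b\tau_if_n$. There are $O(n^{d-1})$ translates of $A$ containing exactly one end of $b$. By Step 3 they contribute $o(1)$ in total.

A translate $A+i$ containing $b$ contributes $n^{-d}\nu(V_b\mid\xi_l,\ l\in A+i)$. The sum of these terms tends to $V_b$, because $V_b$ is an $L^2$ limit of local functions. Finally, truncate $f_n$ at a sufficiently high level to make it bounded. ∎

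**Theorem 5.2.** *A steady response whose slopes vanish is zero.*

*Proof.* For local $f,g$ put
$$\langle\!\langle f,g\rangle\!\rangle=\sum_i\operatorname{Cov}(\tau_if,g),\qquad|f|_*^2=\langle\!\langle f,f\rangle\!\rangle,\qquad\mathbf e(f)=\sum_e\Big\|\sum_i\nabla_{\{0,e\}}\tau_if\Big\|^2,$$
and $\mathbf a(f,g)=\langle\!\langle f,(1-U^2)g\rangle\!\rangle$. Then
$$2\mathbf a(f,f)=\big(|f|_*^2-|P^2f|_*^2\big)+|f-P^2f|_*^2.$$
Apply Lemma 4.3 and (4.6) to sums of translates on a large torus. This gives
$$|\mathbf a(f,g)|\le C\,\mathbf e(f)^{1/2}\mathbf e(g)^{1/2},\qquad\mathbf e(P^2f)+|f-P^2f|_*^2\le C\,\mathbf a(f,f).\tag{5.2}$$

Take $f_n$ from Lemma 5.1. This sequence is Cauchy for $\mathbf e^{1/2}$. By (4.2), $\langle\!\langle f_n,g\rangle\!\rangle\to\Lambda(g)$ for every $g\in\mathcal C$. Steadiness therefore gives $\lim_l\mathbf a(f_l,f_n)=0$ for each $n$. By the first bound in (5.2),
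$$\mathbf a(f_n,f_n)=\lim_l\mathbf a(f_n-f_l,f_n)\longrightarrow0.$$
For $g\in\mathcal C$, (4.2) and the second bound in (5.2) now give
$$|\langle\!\langle f_n,g\rangle\!\rangle|\le C_g\,\mathbf e(P^2f_n)^{1/2}+|f_n-P^2f_n|_*\,|g|_*\longrightarrow0 .$$
Hence $\Lambda(g)=0$. ∎

## 6. Proof of Theorem A

Write $j=j_{e_1}$, and let $w_t$ be the sum over $n,n',i$ in Theorem A. For $g\in\mathcal C$ define the finite sum
$$\Lambda_n(g)=\sum_i(i\cdot e_1)\operatorname{Cov}(\eta_i,U^ng).$$
Functions in $\mathcal C$ are uncorrelated with the total energy. So $\Lambda_n$ is translation invariant, and for local $h$,
$$\Lambda_n(\tau_eh-h)=(e\cdot e_1)\sum_i\operatorname{Cov}(\eta_i,h).\tag{6.1}$$
In particular, the slopes of $\Lambda_n$ are $(\chi,0,\dots,0)$.

**Step 1: bounds.** Run the dynamics in a large box $\Omega$, and put $X=\sum_{i\in\Omega}(i\cdot e_1)(\eta_i-\rho)$. Then
$$UX-X=\sum_ij_{i,e_1},\qquad X-PX=P\sum_ij_{i,e_1}.$$
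For $g$ supported far from the boundary, $\Lambda_n(g)=\langle P^nX,g\rangle$. For fixed $n$, the functions $\nabla_bP^nX$ are bounded uniformly in $b$ and $\Omega$. Away from the boundary they are translates of fixed local functions. So the limit $\varepsilon_n=\lim_\Omega\mathcal E(P^nX)/|\Omega|$ exists, and (4.2) gives
$$|\Lambda_n(g)|\le C_B\,\varepsilon_n^{1/2}\|g\|\qquad\text{if }\Pi_Bg=0.\tag{6.2}$$
Taking $g=\eta_{e_1}-\eta_0$ shows that $\varepsilon_n\ge c\chi$.

By stationarity,
$$\mathbb E\big(X(\xi(t))-X(\xi(0))\big)^2=2\langle X-P^tX,X\rangle=\big(\|X\|^2-\|P^tX\|^2\big)+\|X-P^tX\|^2.\tag{6.3}$$
Divided by $|\Omega|$, the left side tends to $w_t$. The middle term equals $2\sum_{n<t}\langle P^nX,X-UX\rangle$. Hence
$$w_t=-2\sum_{n<t}\Lambda_n(j).\tag{6.4}$$

Put $\bar\varepsilon_t=t^{-1}\sum_{n<t}\varepsilon_n$. Sum (4.6) over $u=P^nX$ and use (6.3). Together with (6.2) and (6.4), this gives
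$$\bar\varepsilon_t\le C(w_t+1)/t,\qquad w_t/t\le C\|j\|\,\bar\varepsilon_t^{\,1/2}.$$
The current vanishes when both energies are $0$ or both are $K$, so $\|j\|^2\le C\chi$. Consequently $\limsup\bar\varepsilon_t\le C\chi$, and all limit points of $w_t/(2t\chi)$ lie in a fixed interval $[c,C]$ with $c>0$.

**Step 2: convergence.** By (6.2), the averages $t^{-1}\sum_{n<t}\Lambda_n$ converge along any free ultrafilter to a response $\Lambda^1$ with slopes $(\chi,0,\dots,0)$.

This response is steady. Indeed, for local $g$ and $i$ far from the boundary,
$$\sum_{n<t}\Lambda_n(Ug-g)=\langle P^tX-X,\tau_ig\rangle.$$
Average over $i$ and use (6.3). The absolute value of the sum is then at most $w_t^{1/2}|g|_*=O(\sqrt t)$.

By Theorem 5.2, $\Lambda^1$ does not depend on the ultrafilter. So the averages converge, and (6.4) gives
$$w_t/(2t\chi)\to D:=-\Lambda^1(j)/\chi.\qquad∎$$

**Corollary 6.1.** *Every steady response at $\rho$ satisfies* $\ \Lambda(j_e)=-D(\rho)\,\Lambda(\eta_e-\eta_0)$.

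*Proof.* Construct $\Lambda^2,\dots,\Lambda^d$ in the same way. By Theorem 5.2,
$$\Lambda=\chi^{-1}\sum_k\Lambda(\eta_{e_k}-\eta_0)\,\Lambda^k.$$
The matrix $\Lambda^k(j_{e_l})$ is determined by the equilibrium correlations of energies and currents. By Proposition 3.1, these are those of the deterministic system. By (H2), the matrix therefore commutes with all linear symmetries of $\mathbb Z^d$, so it is scalar. ∎

## 7. The constitutive relation out of equilibrium

We treat two settings together. Densities are taken with respect to $\nu=\nu_{K/2}$, under which the energies are uniform. Constants may now depend on $S$ and $\rho_\pm$.

- **Torus.** Here $f_t$ is the density of $\xi(t)$. We write $\operatorname{Av}$ for the average over sites $i$ and times $0\le t<\lfloor SN^2\rfloor$.
- **Chain.** Here the process is stationary, with density $f_t=f$. We write $\operatorname{Av}=N^{-1}\sum_i$, summing over those $i$ for which the expression is defined.

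**Lemma 7.1.** *The law of the chain with reservoirs converges in total variation to a unique stationary law, which has a density. In both settings, for every finite $B$,*
$$\operatorname{Av}\mathcal D_{B+i}(f_t)\le C_BN^{-2}.\tag{7.1}$$

*Proof.* By (4.2), it suffices to prove (7.1) for bonds. On the torus, $H(f_0)\le N^d\log(K+1)$, so (4.5) gives $\sum_{t\ge0}\mathcal D(f_t)\le CN^d$. This proves (7.1) there.

Consider the chain. By (3.1), all the $y_i$ are resampled in any given step with probability bounded below. By (H1), suitable labels and reservoir values drain all the energy through the left end in a bounded time, and keep the chain empty afterwards. This is Doeblin's condition, and convergence follows. The limit has a density, because absolute continuity is preserved at each step.

Now start the chain from a bounded density. Write $f_{t+1}=RPf_t$, where $R$ refreshes the two ends. Let $\delta_t'$ be the relative entropy of $Pf_t$ with respect to $RPf_t$. The density $RPf_t$ is the interior marginal of $Pf_t$ times a constant multiple of $\exp(\lambda_-\eta_0+\lambda_+\eta_N)$, where $\lambda_\pm=\lambda(\rho_\pm)$. Therefore, for $t\ge1$,
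$$H(f_t)-H(f_{t+1})=\delta(f_t)+\delta'_t-\lambda_-\mathbb Ej_{0,e_1}(t)+\lambda_+\mathbb Ej_{N-1,e_1}(t).$$
Since $H\ge0$, the time average of $\delta(f_t)+\delta_t'$ is asymptotically at most $C|\mathcal J_N|$.

For bonds not meeting the ends, $R$ does not increase $\mathcal D_b$ or $\mathcal I_b$. For the two end bonds, use $\|\sqrt{RPf_t}-\sqrt{Pf_t}\|^2\le\delta_t'$. This gives $\mathcal D(f_{t+1})\le2\mathcal D(Pf_t)+4\delta_t'$, and the same bound for $\mathcal I$.

Apply Proposition 4.2 and average in time. Since $\mathcal D$ is continuous in $L^1$, the stationary density satisfies $\mathcal D(f)\le C|\mathcal J_N|$. On the other hand, (7.2) below gives
$$N|\mathcal J_N|\le C\sum_b\mathcal D_b(f)^{1/2}\le C\big(N\mathcal D(f)\big)^{1/2}.$$
Hence $\mathcal D(f)\le C/N$. ∎

The inequality just used is elementary. If $\Pi_Bg=0$, then $\nu(fg)=\nu\big(g\,(\nabla_B\sqrt f)(\sqrt f+\Pi_B\sqrt f)\big)$. So for any density $f$,
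$$|\nu(fg)|\le\mathcal D_B(f)^{1/2}\Big(\nu(fg^2)^{1/2}+\nu\big(f\,\Pi_B(g^2)\big)^{1/2}\Big).\tag{7.2}$$

Let $\varphi$ be smooth. In the chain, assume also that $\varphi(0)=\varphi(1)=0$. Then
$$\pi_{t+1}(\varphi)-\pi_t(\varphi)=N^{-d}\sum_{i,e}\Big(\varphi\big(\tfrac{i+e}N\big)-\varphi\big(\tfrac iN\big)\Big)j_{i,e}(t).\tag{7.3}$$
The product of the currents through two disjoint bonds $b,b'$ is killed by $\Pi_b$. Squaring (7.3) and using (7.1) and (7.2), we get
$$\operatorname{Av}\mathbb E\,|\pi_{t+1}(\varphi)-\pi_t(\varphi)|^2=O(N^{-3}).\tag{7.4}$$

A *weight* is a function $G(s,r,\pi)=G_0(s,r)+G_1(s,r)\pi(\varphi)$. We require $G_0,G_1$ to be smooth in $r$ and, together with their $r$-derivatives, Lipschitz in $s$. In the chain there is no variable $s$. For local $g$ put
$$[g]^G_N=\operatorname{Av}\mathbb E\Big[G\big(\tfrac t{N^2},\tfrac iN,\pi_t\big)\,\tau_ig(\xi(t))\Big].$$

All limits in $N$ are now taken along a fixed free ultrafilter. Let $\mathcal Q$ be the limit of the law of $(t/N^2,\pi_t)$, with $t$ uniform; in the chain it is the limit law of $\pi$. It is carried by measures $u(r)\,dr$ with $0\le u\le K$. For continuous $q$ put
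$$L(q)=\int\Big[\int\partial_eG(s,r,u)\,q(u(r))\,dr+G(0,u)q(\rho_-)-G(1,u)q(\rho_+)\Big]d\mathcal Q,$$
where the two boundary terms are omitted on the torus.

**Proposition 7.2.** *For every weight $G$,* $\ \lim N[j_e]_N^G=L(\Theta)$.

*Proof.* **Step 1: local equilibrium.** Put $\mu(g)=\lim[g]^1_N$. By (7.1) and (7.2), $\mu$ vanishes on $\mathcal C$. So $\mu$ is a probability measure invariant under every $\Pi_B$. Under it the $y_i$ are i.i.d. with law $\gamma$ and independent of the energies, which are exchangeable.

By de Finetti's theorem, the energies are a mixture of i.i.d. sequences with one-site laws $\mathsf q$. The law $\mathsf q$ is tail measurable, so almost every component is $\Pi_b$-invariant. This means that $\mathsf q(k)\mathsf q(l)$ depends only on $k+l$. Hence
$$\mu=\int\nu_\rho\,\varpi(d\rho)$$
for a probability measure $\varpi$ on $[0,K]$.

**Step 2: the correction of order $1/N$.** For $g\in\mathcal C$ put $\Lambda(g)=\lim N[g]^G_N$. Suppose $\Pi_Bg=0$. Redistributing the energy inside $B+i$ changes $G$ by $O(N^{-d-1})$. So we may replace $G$ by $\Pi_{B+i}G$ and apply (7.2). With (7.1) and Cauchy–Schwarz, this gives
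$$|\Lambda(g)|\le C_{B,G}\,\mu(g^2)^{1/2}.\tag{7.5}$$
In the chain, each single $i$ contributes $O(N^{-1/2})$ to $N[g]^G_N$. Boundedly many terms near the ends can therefore be ignored.

Summation by parts in space gives $\Lambda(\tau_eg-g)=-\lim[g]_N^{\partial_eG}=0$ for $g\in\mathcal C$. So $\Lambda$ is translation invariant.

For any local $g$, the Markov property lets us replace $\tau_iUg(\xi(t))$ by $\tau_ig(\xi(t+1))$. Sum by parts in time, or use stationarity in the chain. By (7.4), $N[Ug-g]^G_N=O(N^{-1/2})$. So $\Lambda(Ug-g)=0$.

**Step 3: disintegration.** By (7.5), $\Lambda$ is represented by functions $V_B\in L^2(\mu)$ satisfying (5.1). These are countably many identities. So for $\varpi$-almost every $\rho$ the same functions define a response $\Lambda_\rho$ at $\rho$, and $\Lambda=\int\Lambda_\rho\,d\varpi$.

Let $g_0\in\mathcal C$ and let $g_1,\dots,g_k$ be local. Approximate $V_B$ by local functions. As the sites $0,i_1,\dots,i_k$ move apart, we obtain
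$$\Lambda\Big(g_0\prod_l\tau_{i_l}g_l\Big)\longrightarrow\int\Lambda_\rho(g_0)\prod_l\nu_\rho(g_l)\,d\varpi.\tag{7.6}$$

The operator $U$ is multiplicative on functions with disjoint supports. Expand $(U-1)(g\,\eta_{i_1}\cdots\eta_{i_k})$ as a telescoping sum, and apply (7.6) to a translate of each term. We have
$$U\eta_0-\eta_0=\sum_e(\tau_{-e}j_e-j_e),$$
and every response vanishes on this function. Only the term containing $Ug-g$ survives. Thus
$$\int\rho^k\Lambda_\rho(Ug-g)\,d\varpi=0\qquad\text{for all }k\ge0.$$
So $\Lambda_\rho(Ug-g)=0$ almost everywhere. Let $g$ range over the rational valued cylinder functions. This countable family is $L^2(\nu_\rho)$-dense among functions of any given finite set of sites. It follows that almost every $\Lambda_\rho$ is steady.

Put $\alpha(\rho)=\Lambda_\rho(\eta_e-\eta_0)$, which lies in $L^2(\varpi)$. Corollary 6.1 gives
$$\Lambda(j_e)=-\int D\,\alpha\,d\varpi.\tag{7.7}$$
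The values $\rho=0,K$ contribute to neither side, since $j_e$ and $\eta_e-\eta_0$ then vanish almost surely.

**Step 4: identification of the slope.** Let $h=\eta_{i_1}\cdots\eta_{i_k}$ with distinct sites, and let $q(\rho)=\rho^k$. Two choices of the sites give functions $h$ whose difference is in $\mathcal C$. So $\Lambda(h-\tau_eh)$ does not depend on the choice. Telescoping and (7.6) give
$$\Lambda(h-\tau_eh)=-\int q'\alpha\,d\varpi.\tag{7.8}$$

We compute the left side in a second way. By summation by parts, it equals $\lim[h]_N^{\partial_eG}$, plus two boundary terms in the chain.

By (7.2), composing a bounded function with $\sigma_b$ changes its expectation by at most $C\mathcal D_b(f_t)^{1/2}$. On average this is $O(1/N)$. The sites $i_1,\dots,i_k$ can be moved to any distinct sites within distance $\varepsilon N$ by a permutation that moves at most $2k$ sites and is a product of $O(\varepsilon N)$ nearest neighbour exchanges. Such a permutation changes the weight by $o(1)$.

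Average over the target sites. This replaces $h$ by the $k$-th power of the mean energy in a cube of side $\varepsilon N$, with an error $O(\varepsilon)+o(1)$. In the chain, the sites within $\varepsilon N$ of the ends contribute another $O(\varepsilon)$. Letting $N\to\infty$ and then $\varepsilon\to0$ gives the bulk term of $L(q)$.

For the left boundary term, recall that $\xi_0$ is independent of the other sites and has mean energy $\rho_-$. Changing $\xi_0$ changes $G$ by $O(1/N)$, and a single exchange costs $O(N^{-1/2})$. Moving the factors of $h$ to site $0$ one at a time gives
$$\mathbb E[G(0,\pi)h]=\rho_-^k\,\mathbb E\,G(0,\pi)+o(1).$$
The right end is treated in the same way. Thus $\Lambda(h-\tau_eh)=L(q)$.

By (7.8) and $L(1)=0$, we have $L(q)=-\int q'\alpha\,d\varpi$ for every polynomial $q$. Choose polynomials with $q_n(0)=0$ and $q_n'\to D$ in $L^2(\varpi+\mathrm{Leb})$. Then $q_n\to\Theta$ uniformly, and (7.7) gives $\Lambda(j_e)=L(\Theta)$. ∎

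## 8. Proofs of Theorems B and C

In this section $(\cdot,\cdot)$ is the scalar product of $L^2(dr)$.

### Proof of Theorem B

Let $(\varphi_k)$ be a real orthonormal basis of the mean zero functions on $\mathbb T^d$, with $\Delta\varphi_k=-\mu_k\varphi_k$. Put
$$\psi_k(s,\pi)=\pi(\varphi_k)-(v_s,\varphi_k).$$
This is Lipschitz in $s$, with derivative $\mu_k(\Theta(v_s),\varphi_k)$.

Telescope $\mathbb E\,\psi_k(t/N^2,\pi_t)^2$ from $t=0$ to $t=\lfloor SN^2\rfloor$. The initial value tends to zero. By (7.4), so does the expected sum of the squared increments.

In the cross terms, insert (7.3) and expand $\varphi_k$ by Taylor's formula. The terms beyond first order vanish in the limit, because $[j_e]^G_N\to0$ for every weight. The first order term is given by Proposition 7.2 with $G=\psi_k\,\partial_e\varphi_k$. We obtain
$$\lim\mathbb E\,\psi_k\big(S,\pi_{\lfloor SN^2\rfloor}\big)^2=-2S\mu_k\int(u-v_s,\varphi_k)\,\big(\Theta(u)-\Theta(v_s),\varphi_k\big)\,d\mathcal Q .$$
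By conservation of energy, $u-v_s$ has mean zero, $\mathcal Q$-almost surely. Divide by $\mu_k$ and sum over $k$. Parseval's identity gives
$$\sum_k\mu_k^{-1}\lim\mathbb E\,\psi_k\big(S,\pi_{\lfloor SN^2\rfloor}\big)^2=-2S\int\big(u-v_s,\ \Theta(u)-\Theta(v_s)\big)\,d\mathcal Q\le0,$$
because $\Theta$ is increasing. So every limit on the left is zero.

The time $S$ and the ultrafilter were arbitrary, so the energy profile converges as claimed. In particular $u=v_s$, $\mathcal Q$-almost surely. The statement about the current is then Proposition 7.2 with $G_1=0$. ∎

### Proof of Theorem C

Convergence as $t\to\infty$ follows from Lemma 7.1 and Proposition 3.1. Proposition 7.2 with $G=1$ gives
$$N\mathcal J_N\to\Theta(\rho_-)-\Theta(\rho_+).$$

For the profile, take $\varphi_k(r)=\sqrt2\sin(k\pi r)$ and $\psi_k=\pi^N(\varphi_k)-(v,\varphi_k)$. In the steady state $\mathbb E\psi_k^2$ is constant in time. So (7.3) and (7.4) give $\lim N[j_{e_1}]^G_N=0$ for $G=\psi_k\varphi_k'$.

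Since $\Theta(v)$ is affine and $\varphi_k$ vanishes at the ends,
$$(\varphi_k'',\Theta(v))=\varphi_k'(1)\Theta(\rho_+)-\varphi_k'(0)\Theta(\rho_-).$$
Proposition 7.2 therefore reads
$$\int(u-v,\varphi_k)\,\big(\Theta(u)-\Theta(v),\varphi_k\big)\,d\mathcal Q=0.$$
Summing over $k$ gives $\int\big(u-v,\Theta(u)-\Theta(v)\big)\,d\mathcal Q=0$. As $\Theta$ is strictly increasing, $u=v$ almost surely. ∎

### Proof of (2.1)

In the example, $\theta\to0$ as $n\to\infty$, while $C_0$ is fixed. Under the kernels of §3, the new label is $a$ with probability $p_a(\beta(\alpha)+\ell_\alpha(z))$. By (3.3) this tends to $p_a$ uniformly.

Let $b=\{0,e_1\}$ and $g=j-\Gamma_bj$. It follows that $Ug\to0$ uniformly. Also $\Pi_BUg=0$ for a fixed set $B$. The bounds on $\Lambda^1$ in §6 do not depend on $\theta$, so
$$\Lambda^1(g)=\Lambda^1(Ug)\to0.$$

The table in §2.3 gives $\Gamma_bj=h-\tau_{e_1}h$, where $h=p^2(\eta_0+1_{\{\eta_0=2\}})$. By (6.1),
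$$\chi D=-\Lambda^1(j)\longrightarrow\operatorname{Cov}(\eta_0,h)=\chi\,\frac d{d\rho}\nu_\rho(h).\qquad∎$$
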